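\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{decidability}{Decidability}
\newtheorem*{reduction}{Reduction}
\newtheorem*{certification}{Certification}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}

\title{Tightness of closed contact 3-manifolds is decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An open book supports a tight contact structure if and only if all open books stably equivalent to it are right-veering. This criterion involves infinitely many open books, so in finite time it can only confirm overtwistedness. We show that every tight closed contact $3$-manifold has a finite certificate of tightness. Consequently, there is an algorithm that decides whether a given open book supports a tight contact structure.

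The proof first uses Legendrian surgery to pass to a generic Dehn filling of a hyperbolic manifold. For such a filling, we show that tightness can be tested on the complements of finitely many Legendrian graphs.
\end{abstract}

\maketitle

\section{Introduction}

We study closed contact $3$-manifolds presented by open books $(\Sigma,\varphi)$, where $\varphi$ is given as a word in Dehn twists. The first question about such a manifold is whether it is tight. Honda, Kazez and Mati\'c answered it in terms of arcs: a contact structure is tight if and only if all its open books are right-veering \cite{HKM}. Feller, Lewark and Orbegozo Rodriguez extended monodromies to all incompressible surfaces. They characterized right-veeringness for families of surfaces closed under positive stabilization, and deduced a new proof of this criterion \cite[Theorem~5.3 and Corollary~5.5]{FLOR}. Compare also Wand's criterion \cite{Wand}.

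All these results quantify over infinitely many open books. A left-veering arc proves overtwistedness, but nothing tells us how long to search for one. The usual proofs of tightness do not close this gap, since there are tight structures without symplectic fillings \cite{EH} and tight structures with vanishing Floer invariant \cite{GHV}. We show that the search can be bounded.

\begin{decidability}[Theorem~\ref{thm:main}]
There is an algorithm that takes an open book and decides whether the contact structure it supports is tight.
\end{decidability}

There is no assumption on the underlying closed manifold. We make no claim about running time, and we do not treat manifolds with boundary.

\subsubsection*{Generic fillings}
The first step trades an arbitrary manifold for a convenient one. Roughly, a Dehn filling of a one-cusped hyperbolic manifold is \emph{generic} if its slope bounds no normal surface.

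\begin{reduction}[Proposition~\ref{prop:reduction}]
Every tight closed contact $3$-manifold is a connected summand of a manifold obtained by Legendrian surgery from a tight generic filling.
\end{reduction}

Since Legendrian surgery preserves tightness \cite{Wand}, it remains to certify the tightness of generic fillings.

\subsubsection*{Certificates}
In a generic filling, the core of the solid torus and the edges of an ideal decomposition form a graph whose complement is a handlebody. Make this graph Legendrian. Honda showed how to decide whether its complement is tight \cite{HondaGluing}. The closed manifold is tight if and only if the complement stays tight under all stabilizations of the graph, which is again an infinite condition.

We show that a sufficiently complicated graph can be simplified in many mutually compatible ways. It follows that an overtwisted disk in its complement already appears for a simpler graph.

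\begin{certification}[Theorem~\ref{thm:certificate}]
A contact structure on a generic filling is tight if and only if it has a valid certificate. A certificate is a finite object, and its validity can be checked by an algorithm.
\end{certification}

\subsubsection*{Earlier work}
To our knowledge, no algorithm for arbitrary closed manifolds was known. The closest results are Honda's algorithm for handlebodies, which we use, and the finiteness theorems of Colin, Giroux and Honda \cite{CGH}. From the latter we take the idea that dividing curves without bypasses spiral along normal surfaces. Their theorems produce finitely many candidates for the tight structures on an atoroidal manifold, but do not tell which candidates are tight. Right-veeringness of a single open book is detected by knot Floer homology \cite{BNS}, and Kegel and Ren recently decided strong quasipositivity of links \cite{KR}.

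Our finiteness argument for slopes adapts those of Hatcher \cite{Hatcher} and Jaco and Sedgwick \cite{JS}. The use of angles follows Casson and Lackenby \cite{Lackenby}, and the inductions are modeled on Newman's diamond lemma \cite{Newman}.

\subsubsection*{Structure of the paper}
Section~\ref{sec:prelim} collects facts about bypasses. In Section~\ref{sec:generic} we define generic fillings and prove the reduction. Section~\ref{sec:states} describes contact structures on them by finite data, called states. In Section~\ref{sec:spirals} we analyze the states that have few bypasses. Section~\ref{sec:certificates} introduces certificates, and Section~\ref{sec:algorithm} assembles the algorithm.

\section{Preliminaries on bypasses}\label{sec:prelim}

Manifolds are oriented, and contact structures are positive and cooriented. We use flexibility of convex surfaces, Legendrian realization and edge rounding as in \cite{Giroux91,Honda}. Boundaries are convex. Isotopies fix the boundary unless we say otherwise.

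An \emph{attaching arc} on a convex surface meets the dividing set in its endpoints and in one interior point. If $\Delta\subset W$ is a bypass along an attaching arc in $\partial W$, we write $W\setminus\Delta$ for the complement of a thin neighborhood of $\Delta$, and say that we \emph{dig} $\Delta$. On the boundary, digging rotates the three strands in a disk around the arc by a sixth of a turn. Attaching a bypass from outside rotates them the other way. We need the following results.

\begin{enumerate}[(F1)]
\item A convex surface with a tight neighborhood has no contractible dividing curve, unless it is a sphere with connected dividing set \cite{Giroux91,Honda}. A ball with connected dividing set has a unique tight structure \cite{Eliashberg}.
\item If the rotation does not change the isotopy class of the dividing set, locally, then the bypass exists and digging it does not change the contact manifold \cite{HondaGluing}. Such a bypass is called \emph{trivial}.
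\item A solid torus with given convex boundary has finitely many tight structures. There are exactly two basic slices with given boundary, distinguished by their Euler class \cite{Honda}.
\item Smoothly isotopic Legendrian knots become Legendrian isotopic after stabilization \cite{FT,DG09}. The proof approximates the given isotopy in Darboux charts. So it applies equally to finite unions of proper arcs with fixed ends, and it yields an isotopy homotopic to the given one.
\end{enumerate}

\subsection{Bypasses in a ball}
Let $B$ be a tight ball with dividing curve $\gamma$, oriented as the boundary of the positive region $R_+$. An attaching arc is \emph{active} if $B$ contains a bypass along it. Two disjoint attaching arcs are \emph{interleaved} if their six points alternate along $\gamma$.

\begin{lemma}\label{lem:ball}
Let $a\subset\partial B$ be an attaching arc with middle point $p$ and endpoints $p^\pm$, where $p^\pm$ is joined to $p$ through $R_\pm$.
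\begin{enumerate}[(i)]
\item Whether $a$ is active depends only on the cyclic order of $p^+,p,p^-$ on $\gamma$, and exactly one of the two orders is active. Attaching a bypass along $a$ from outside gives a tight ball if and only if $a$ is not active.
\item The result of digging along $a$ does not depend on the choice of bypass.
\item Disjoint active arcs that are not interleaved admit disjoint bypasses.
\end{enumerate}
\end{lemma}
\begin{proof}
Outside a disk around $a$, the curve $\gamma$ consists of three arcs. Since $\gamma$ is connected, there are only two patterns for these arcs, and they give opposite cyclic orders. In one pattern, digging is trivial and attaching disconnects $\gamma$. In the other, the roles are exchanged. So (i) and (ii) follow from (F1) and (F2).

Digging reconnects the three arcs and preserves their orientations. It therefore changes the cyclic order of three other points only if they lie on three different arcs. This proves (iii).
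\end{proof}

Bypasses on the two sides of one attaching arc together form an overtwisted disk.

Let $s\subset\partial B$ be an arc crossing $\gamma$ in points $p_1,p_2,\dots$, in this order. A \emph{triple} on $s$ is the attaching arc through three consecutive points. We do not distinguish a triple from its parallel copies. We call $s$ a \emph{run} if none of its triples is active.

\begin{lemma}\label{lem:run}
If $s$ is a run, then $p_i$ and $p_{i+2}$ are joined by an arc $\ell_i\subset\gamma$ whose interior misses $s$. The arcs $\ell_i$, $\ell_{i+1}$ and two subarcs of $s$ bound a rectangle whose interior misses $\gamma$.
\end{lemma}
\begin{proof}
The subarcs of $s$ alternate between $R_+$ and $R_-$. By Lemma~\ref{lem:ball}, consecutive triples of a run thus have opposite cyclic orders. Let $I_i$ be the arc of $\gamma$ between $p_i$ and $p_{i+1}$ that does not contain $p_{i-1}$. Then $p_{i+2}\in I_i$ and $I_{i+1}\subset I_i$. Hence the points lie on $\gamma$ in the cyclic order $p_1,p_3,p_5,\dots,p_6,p_4,p_2$. The chords $p_ip_{i+1}$ and $p_{i+2}p_{i+3}$ lie in the same disk $R_\pm$ and cut out the rectangle.
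\end{proof}

\begin{lemma}\label{lem:chain}
Any two active triples on an arc $s$ are connected by a sequence of active triples on $s$ in which consecutive members admit disjoint bypasses.
\end{lemma}
\begin{proof}
It suffices to treat active triples $a=(p_0,p_1,p_2)$ and $a'=(p_j,p_{j+1},p_{j+2})$ with no active triple between them. We show that they can be made disjoint and not interleaved.

If $j\leq 2$, push $a'$ off $s$ to one side. Changing the side swaps one or two pairs of adjacent points on $\gamma$ and fixes the other points. So the six points alternate for at most one of the two choices.

If $j\geq3$, then $p_1,\dots,p_{j+1}$ form a run. In the notation of the previous proof, $I_j\subset I_2$, and $I_j$ contains neither $p_1$ nor $p_2$. The chords $p_0p_1$ and $p_2p_3$ are disjoint and lie in the same disk, so $p_0\notin I_2$. Thus $I_j$ joins two points of $a'$ without meeting $a$.
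\end{proof}

\subsection{Bypasses along an annulus}
Let $A\subset\partial W$ be an annulus in which the dividing set consists of two spanning arcs. An attaching arc in $A$ is \emph{efficient} if its endpoints lie on one of these and its middle point on the other. Digging along an efficient arc changes the dividing set by one Dehn twist along the core of $A$, always in the same direction. We say that it \emph{unwinds} $A$.

\begin{lemma}\label{lem:annulus}
Let $\Delta,\Delta'$ be disjoint bypasses along efficient arcs in $A$, and suppose that $W\setminus\Delta$ is tight. Then either $W\setminus\Delta$ and $W\setminus\Delta'$ are isotopic, or each of the two bypasses is still efficient after the other has been dug.
\end{lemma}
\begin{proof}
An attaching arc that is not efficient lies in a disk meeting the dividing set in at most two arcs. Digging along it is trivial or creates a contractible dividing curve. Since $W\setminus\Delta$ is tight, digging both bypasses therefore unwinds $A$ once or twice. If twice, each bypass is efficient after the other. If once, each is trivial after the other, and both manifolds are isotopic to $W\setminus(\Delta\cup\Delta')$.
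\end{proof}

\section{Generic fillings}\label{sec:generic}

\subsection{Angled decompositions and generic slopes}
Let $X$ be a compact $3$-manifold whose boundary is a torus, decomposed into truncated ideal polyhedra, called \emph{blocks}. The truncation faces are the \emph{cusp polygons}. They tile $\partial X$, and their edges are the \emph{cusp edges}. The other faces, simply called \emph{faces}, are glued in pairs. The other edges are identified to \emph{interior edges} $e_1,\dots,e_k$.

A \emph{normal loop} is a simple closed curve on the boundary of a block that crosses at least one edge, and each edge at most once. It is \emph{peripheral} if it runs around the outside of one cusp polygon. The decomposition is \emph{angled} if every non-cusp edge of every block carries a rational number $\theta\in(0,1)$, its exterior angle in units of $\pi$, such that:
\begin{enumerate}[({A}1)]
\item $\sum(1-\theta)=2$ around each interior edge;
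\item $\sum\theta\geq2$ along each normal loop that crosses no cusp edge, with equality exactly for peripheral loops.
\end{enumerate}
If $X$ is hyperbolic, it has a decomposition into convex ideal polyhedra \cite{EP}. Their dihedral angles satisfy (A1) and (A2) by \cite{Rivin}, and can be perturbed to rational ones.

A \emph{matched family} assigns non-negative weights to the types of normal loops. We require that loops of positive weight can be made disjoint, and that the induced weights of arcs agree on the two sides of every face. Its \emph{boundary} is the weighted system of arcs it induces in the cusp polygons.

\begin{definition}
A \emph{filling datum} consists of an angled decomposition of $X$, a fibration of $\partial X$ by circles, and a fiber $\mu$ missing the vertices. The fibers must be transverse to the cusp edges, and distinct vertices must lie on distinct fibers. The datum is \emph{generic} if no matched family has boundary $\mu$. In this case the Dehn filling of $X$ along $\mu$ is a \emph{generic filling}.
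\end{definition}

Filling data are finite combinatorial objects, and genericity can be checked by linear programming.

\begin{proposition}\label{prop:slopes}
If $X$ is hyperbolic, then all but finitely many of its Dehn fillings are generic.
\end{proposition}
\begin{proof}
Use a convex decomposition, so that $\partial X$ is a flat torus tiled by convex polygons. Every slope not parallel to a cusp edge gives a fibration by oriented straight lines. A small perturbation of this fibration is part of a filling datum. There are finitely many possible supports of a matched family, and finitely many patterns of directions in which the fibers cross the cusp edges. It thus suffices to show that distinct slopes $\mu,\mu'$ with the same pattern cannot bound matched families with the same support.

Consider two distinct, non-crossing types of arcs in an oriented polygon that start on the same edge. Seen from that edge, one lies to the left of the other. For weighted arc systems $x,x'$, let $\omega(x,x')$ be the sum of $\pm x_ax'_b$ over all such pairs $a,b$, with the sign $+$ if $a$ is on the left.

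For two curves, we can compute $\omega$ from the maximal stretches along which they cross the same edges. A stretch contributes $0$ if the curves leave it in the order in which they entered. It contributes $\pm2$ if they change sides. Hence $\omega$ vanishes for disjoint loops on the boundary of a block.

Now sum $\omega$ over all blocks, for two matched families with the same support. The total is zero. Each face occurs twice with opposite orientations, so the faces cancel. What remains is $\omega(\mu,\mu')$, computed in $\partial X$. Every crossing of $\mu$ and $\mu'$ belongs to a stretch along which they run in the same direction and change sides. All these crossings have the same sign, so $\omega(\mu,\mu')\neq0$, a contradiction.
\end{proof}

\subsection{Reduction to generic fillings}

\begin{proposition}\label{prop:reduction}
Let $(M_0,\xi_0)$ be closed, connected and tight. There is a tight contact structure on a generic filling from which Legendrian surgeries lead to a connected sum with summand $(M_0,\xi_0)$.
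\end{proposition}
\begin{proof}
By Kawauchi's theorem on almost identical imitations \cite{Kawauchi}, every link in $M_0$ can be replaced by a hyperbolic link whose proper sublinks are equivalent to the original ones. So there is a hyperbolic link $K_1\cup K_2\subset M_0$ in which $K_1$ is a right-handed trefoil in a ball and $K_2$ is an unknot. Make the link Legendrian, with $K_1$ the trefoil with $tb=1$ in a Darboux ball.

Contact $(+1/r)$-surgery on this trefoil in $S^3$ gives a tight manifold $Y_r$ for every $r\geq1$; see \cite{LS,MT}. The same surgery on $K_1$ gives $M_0\#Y_r$, which is tight by \cite{Colin}. For large $r$, the exterior $X$ of $K_2$ in $M_0\#Y_r$ is hyperbolic \cite{Thurston}. Legendrian surgeries on stabilizations of $K_2$ realize infinitely many slopes on $X$. By Proposition~\ref{prop:slopes}, one of them gives a generic filling $M$. It is tight by Wand's theorem that Legendrian surgery preserves tightness of closed manifolds \cite{Wand}.

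Legendrian surgery on $r$ push-offs of $K_1$ undoes the first surgery \cite{DG04}. Performed in $M$, it gives the result of Legendrian surgery on the stabilized $K_2$ in $M_0$. That knot lies in a ball, which is standard because $\xi_0$ is tight. So the result has $(M_0,\xi_0)$ as a summand.
\end{proof}

\section{States}\label{sec:states}

Until the end of Section~\ref{sec:certificates}, we fix a generic filling datum and denote the filled manifold by $M$.

\subsection{Classes and stabilizations}
Let $H\subset X$ be the complement of a neighborhood of the interior edges. Its boundary contains an annulus $A_i$ around each $e_i$. Let $A_0\subset\partial X$ be a thin annulus of fibers around $\mu$.

Choose two parallel curves on $\partial X$, each meeting every fiber once, that together pass through all vertices. Let them wind around the fibers so fast that they are transverse to the cusp edges. Continue them along each $A_i$, $i\geq1$, by two arcs parallel to the faces. For a vector $m=(m_0,\dots,m_k)$ of positive integers, insert $m_i$ full twists in $A_i$, and call the result $\Gamma_m\subset\partial H$. All twisting is in the direction that is unwound by digging. We write $|m|=m_1+\dots+m_k$.

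A \emph{class} $y$ of \emph{level} $m$ is an isotopy class of contact structures on $H$ with dividing set $\Gamma_m$. Gluing in standard neighborhoods of Legendrian arcs along $A_1,\dots,A_k$ gives a contact structure $X(y)$ on $X$. Also gluing in a standard neighborhood of a Legendrian knot, the \emph{core}, gives a contact structure $M(y)$ on $M$. By Legendrian approximation, every contact structure on $M$ is of this form.

Stabilizing the core or the edge $e_i$ enlarges $H$ by a bypass along $A_0$ or $A_i$. This gives operations $S_i^\pm$ on classes, which raise $m_i$ by one and preserve $M(y)$. For $i\geq1$ they also preserve $X(y)$, and we call them \emph{edge stabilizations}. Digging a bypass along an efficient arc in $A_i$ is inverse to $S_i^+$ or $S_i^-$.

Let $\X_n$ be the set of structures $X(y)$ with $m_0=n$, up to isotopy through structures with convex boundary. Here the boundary is \emph{not} fixed. Stabilizing the core gives two maps $\X_n\to\X_{n+1}$.

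\begin{lemma}\label{lem:FT}
\begin{enumerate}[(i)]
\item If $M(y)$ is overtwisted, then so is some iterated stabilization of $X(y)$. If $X(y)$ is overtwisted, then so is some iterated edge stabilization of $y$.
\item If $z,z'$ lie in the images of $S_0^\pm$ and $X(z)=X(z')$ in $\X_n$, then $z$ and $z'$ have a common iterated edge stabilization.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), isotope the core or the edges smoothly off an overtwisted disk, make them Legendrian, and apply (F4). In (ii), the two structures differ, relative to the boundary, by a collar that records the motion of the boundary. By (F3), this collar is absorbed by the basic slice that $S_0^\pm$ has added. So they are isotopic relative to the boundary, and (F4) applies to the edges.
\end{proof}

\subsection{States and moves}
Make the faces convex disks in $H$ with Legendrian boundary. Cutting along them and rounding edges gives each block $B$ a dividing set $\gamma_B$.

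\begin{definition}
A \emph{state} consists of a level $m$ and a system of dividing arcs on each face, such that every $\gamma_B$ is connected.
\end{definition}

Filling the blocks with their tight structures, a state determines a class. Every tight class has a state, and there are finitely many states of each level.

Let $a$ be an attaching arc in a face that is active for the block on one side. Pushing the face across the bypass is a \emph{move}. The move is \emph{legal} if the result is a state, and \emph{fatal} otherwise. By Lemma~\ref{lem:ball}, both properties can be read off from the state. In a fatal move, after the bypass has been dug, the block on the other side also contains a bypass along $a$.

\begin{proposition}[Honda {\cite{HondaGluing}}]\label{prop:traversal}
The class of a state $x$ is overtwisted if and only if some sequence of legal moves from $x$ ends in a state with a fatal move. Any two states of a tight class are connected by legal moves.
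\end{proposition}

This is isotopy discretization. An isotopy of the faces, off an overtwisted disk or onto another system of faces, factors into moves for as long as the blocks stay tight.

\subsection{Sides and their bypasses}
To each edge of a block we associate an arc on its boundary, called a \emph{side}. An \emph{interior side} spans the strip of $A_i$ between two consecutive faces. A \emph{cusp side} runs along a cusp edge inside the cusp polygon and stops short of the vertices. The sides extend to a $1$-skeleton of $\partial B$ by short arcs that meet $\gamma_B$ a bounded number of times. Every triple on a side is efficient, either in some $A_i$ or in an annulus of fibers.

An \emph{edge bypass} is a bypass in $H$ along a triple of an interior side. A \emph{cusp bypass} is one along a triple of a cusp side, and it is a \emph{core bypass} if the triple lies in $A_0$. We only consider these when the relevant $m_i$ is at least $2$. Digging an edge or core bypass $\Delta$ gives a class $y\setminus\Delta$, of which $y$ is a stabilization. Every class of which $y$ is a single stabilization arises in this way. Digging any cusp bypass gives an element $X(y)\setminus\Delta$ of $\X_{m_0-1}$, of which $X(y)$ is a stabilization. A bypass is \emph{visible} in a state if it lies in a block.

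\begin{lemma}\label{lem:visible}
Let $\Delta$ be an edge or cusp bypass of a class $y$.
\begin{enumerate}[(i)]
\item If $H\setminus\Delta$ is tight, then $\Delta$ is visible in some state of $y$.
\item Let $\Delta$ be an edge or core bypass along $A_i$, visible in a state $x$. Then $y\setminus\Delta$ has faces whose dividing sets are obtained from those of $x$ as follows. Wherever a face runs along $A_i$, join two adjacent endpoints next to the triple. Which endpoints are joined depends only on the position of the triple.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), slide the attaching arc into the boundary of an adjacent face. Choose convex faces in $H\setminus\Delta$. They cut it into tight balls. Now add $\Delta$ to the face in question. This enlarges the adjacent balls only by the two halves of an invariant neighborhood of $\Delta$, so they remain tight. Finally, push $\Delta$ off the face.

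For (ii), note that after digging, each passage of a face boundary along $A_i$ forms one bigon with the dividing set, next to the triple. Enlarge the face by an annulus in the boundary that reaches a curve without these bigons, and round the edge. Each bigon joins two adjacent endpoints.
\end{proof}

We denote the face data in (ii) by $x\setminus\Delta$. If they are not a state, then $y\setminus\Delta$ is overtwisted. Conversely, $S_i^\pm$ acts on states by adding a boundary-parallel arc at each passage of a face along $A_i$.

\begin{definition}
A side $s$ of a block $B$ is \emph{robust} if it meets $\gamma_B$ in at least $20$ points and has the following property. After digging from $B$, one after the other, any set of at most two bypasses attached away from $s$, there is still an active triple on $s$.
\end{definition}

In our inductions, some bypasses will be called \emph{known}, according to the result of digging them. The next lemma shows how this knowledge spreads.

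\begin{lemma}\label{lem:robust}
Let $x$ be a state with a robust side $s$. Consider the edge bypasses together with either the core bypasses or all cusp bypasses, in such a way that the bypasses along $s$ are included. Assume:
\begin{enumerate}[label=\textup{(K\arabic*)}]
\item if $\Delta$ is known, then $H\setminus\Delta$ is tight;
\item if two bypasses are disjoint and one is attached along $s$, then either both are known or neither is.
\end{enumerate}
If some bypass visible in $x$ is known, then all of them are. Moreover, $x$ then has no fatal move, and after any legal move some known bypass is still visible.
\end{lemma}
\begin{proof}
Let $s\subset\partial B$. By Lemma~\ref{lem:chain} and (K2), either all bypasses in $B$ along $s$ are known or none is. By robustness, every other visible bypass is disjoint from one of them. This gives the first claim.

A legal move digs one bypass. Some bypass along $s$ is disjoint from it, and so remains visible. A fatal move gives two bypasses forming an overtwisted disk. Some bypass along $s$ is disjoint from both, which contradicts (K1).
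\end{proof}

\section{Spirals and stacks}\label{sec:spirals}

We now study states without robust sides. All bounds in this section can be computed from the filling datum and the stated parameters.

\subsection{Spirals}
The \emph{crossing points} of a block are the points where $\gamma_B$ meets the $1$-skeleton. A \emph{spiral} is an annulus $S^1\times[0,1]\subset\partial B$ with the following properties:
\begin{itemize}
\item the skeleton meets it in finitely many segments $\{\ast\}\times[0,1]$, contained in sides;
\item $\gamma_B$ meets it in two spanning arcs, transverse to the second factor;
\item no triple on these segments is active.
\end{itemize}
Its \emph{weight} is the number of crossing points on one segment. It is \emph{normal} or \emph{peripheral} if its core is. A state is \emph{$J$-regular} if each block has at most $J$ disjoint normal spirals that contain all but $J$ of its crossing points.

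\begin{lemma}\label{lem:spirals}
For each $b$ there is a $J$ with the following property. Let $\mathfrak s$ be a family of at most $b$ disjoint subarcs of sides of $B$, containing all but $b$ crossing points. Suppose each member becomes a run after digging at most two bypasses attached away from it. Then all but $J$ crossing points lie in at most $J$ disjoint spirals, each of which crosses each member of $\mathfrak s$ at most once and meets no other part of the skeleton.
\end{lemma}
\begin{proof}
Let $s\in\mathfrak s$ have crossing points $p_i$. Digging changes $\gamma_B$ only in two disks, each containing three strands. So all but boundedly many of the arcs $\ell_i$ and rectangles of Lemma~\ref{lem:run} are present before digging. Call $p_i$ \emph{bad} if $\ell_{i-2}$ or $\ell_i$ is missing. Also call the crossing points outside $\mathfrak s$ bad. There are boundedly many bad points.

The rectangles belonging to $s$ have disjoint interiors. Discard the boundedly many that contain a vertex, an endpoint of a member of $\mathfrak s$, or a bad point. In a remaining rectangle, the skeleton consists of arcs from $\ell_i$ to $\ell_{i+1}$. Otherwise an innermost returning arc would give two consecutive crossing points joined directly by $\gamma_B$, and such points are bad.

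Strings of consecutive remaining rectangles form spirals. Their triples are not active, because the cyclic order of $p_i,p_{i+1},p_{i+2}$ is determined by $\ell_i$ and is thus the same as after digging.

Remove the first two and last two rectangles of each string. Suppose $\ell_i$ meets some $s'\in\mathfrak s$ twice, first in the point $q_j$. As $q_j$ is not bad, the next intersection is $q_{j+2}$ or $q_{j-2}$. But these points lie on $\ell_{i+2}$ and $\ell_{i-2}$, a contradiction.

Finally, spirals constructed from different members of $\mathfrak s$ overlap in subspirals. After splitting and trimming them, we may take them to be disjoint.
\end{proof}

\begin{proposition}\label{prop:N}
There is an $N\geq 5$ such that every state with $m_0>N$ has a robust side.
\end{proposition}
\begin{proof}
A state without robust sides is $J$-regular for a fixed $J$, by Lemma~\ref{lem:spirals}. Give each type of normal loop the total weight of its spirals. Up to a bounded error, these weights satisfy the linear equations for a matched family with boundary $\lambda\mu$, where $\lambda=2m_0$. By Hoffman's bound \cite{Hoffman}, there is an exact non-negative solution, supported on the same loops, within a bounded distance. By genericity it has $\lambda=0$. So $m_0$ is bounded.
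\end{proof}

We fix such an $N$; any larger number works as well. For the rest of this section we consider states with $m_0\leq N+1$, and constants may depend on $N$. In particular, cusp sides have boundedly many crossing points.

\subsection{Heights and stacks}
For $i\geq1$, choose coordinates $(h,\vartheta)$ on $A_i$, with $\vartheta\in\R/2\Z$, in which $\Gamma_m$ is given by $h\equiv\pm\vartheta\pmod1$. We call $h$ the \emph{height}. By (A1), we can let the faces meet $A_i$ in vertical lines separated by the angles $1-\theta$.

Follow $\gamma_B$ across an interior side with angle $\theta$. The strip changes the height by $1-\theta$ in one direction. The two roundings change it by $1$ in the other, as one sees from the flat case $\theta=0$. Measure heights toward the left of the direction of travel, or toward the right, according to a fixed convention. With the appropriate convention, crossing the side raises the height by $\theta$.

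The \emph{offset} of a dividing arc of a face between two interior sides is the height at its end minus the height at its start. It does not depend on the direction of travel. It changes sign when the face is viewed from the other block. Along each passage of a spiral through a face, the offset is constant.

One circuit of a spiral changes the height by $\pm2$, and the sign is $+$. To see this, consider a vertical prism over a convex polygon in
\begin{equation}\label{eq:model}
\bigl(\R^3,\ \ker(\cos(\pi h)\,dx-\sin(\pi h)\,dy)\bigr).
\end{equation}
Here all offsets vanish and $\sum\theta=2$. No triple on a vertical edge is active, since vertical lines have maximal twisting \cite{Kanda}. Thus every spiral that crosses only interior sides satisfies
\begin{equation}\label{eq:area}
\textstyle\sum\text{offsets}=2-\sum\theta.
\end{equation}

A \emph{corner} of a face is a cusp edge of that face, together with the two adjacent ends of interior edges. A \emph{corner arc} is a dividing arc that joins these two interior edges and cuts off the corner. At each end $\eta$ of an interior edge, we now measure height from that end.

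\begin{definition}
A \emph{stack} of \emph{thickness} $t$ in a state is a choice of disjoint \emph{windows} $[j_\eta,j_\eta+t]$, with $j_\eta\in\Z$, one at each end $\eta$, subject to two conditions.
\begin{itemize}
\item At each corner, with ends $\eta$ and $\eta'$, all dividing arcs with an endpoint in one of the two windows are corner arcs. They join height $j_\eta+h$ to height $j_{\eta'}+h+o$, for a number $o$ depending only on the corner.
\item The numbers $o$ add up to zero around each cusp polygon.
\end{itemize}
The \emph{tilt} of the stack is the maximum of $|o|$. Its \emph{depth} is the height between the two windows of an edge, summed over all edges.
\end{definition}

Let $\kappa$ be the number of cusp edges plus $10$. Consider a stack of tilt at most $\tau$, where $\tau\geq1$. Apart from margins of height $\kappa\tau$, its windows lie in one peripheral spiral around each cusp polygon.

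\begin{lemma}\label{lem:stacks}
For each $J$ there is a $C=C(J)$ such that every $J$-regular state admits a number $u$ with the following properties.
\begin{enumerate}[(i)]
\item Each $A_i$, $i\geq1$, has total height within $C$ of $2u$, and corner arcs have height at most $u+C$.
\item For every $T$, each subinterval of $[0,u]$ of length $C(T+1)$ contains an interval which, used as the window at all ends, gives a stack of thickness $T$ and tilt at most $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Spirals that cross a cusp side have bounded weight, so we may ignore them. We first bound the weights of the non-peripheral spirals.

Introduce a variable $u_P$ for each spiral $P$. Introduce a variable $v_\sigma$ for each family $\sigma$ of arcs in which a passage of a spiral through a face overlaps a passage from the other side. For every passage of every $P$, impose the equation $u_P=\sum v_\sigma$, summed over the families in that passage. The actual weights satisfy these equations up to a bounded error.

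Put $a(P)=\sum\theta-2$, summed along $P$. For an exact real solution, \eqref{eq:area} gives
\[
\sum_P a(P)\,u_P=-\sum_P u_P\sum\text{offsets}=0,
\]
because each $v_\sigma$ occurs twice, with opposite offsets. So the functional $\sum a(P)u_P$ is a linear combination of the equations. The equations and the numbers $a(P)$ come from a finite list, so the coefficients can be chosen bounded. Hence $\sum a(P)u_P$ is bounded for the actual weights. By (A2), the non-peripheral spirals have bounded weight.

Thus all but boundedly many crossing points lie in peripheral spirals. The total weights of these spirals around two adjacent cusp polygons differ by a bounded amount, since both count the corner arcs at the common corner. So all these totals are close to one number $u$, and (i) follows.

A corner arc joins heights that differ by a bounded amount, because only boundedly many points below it belong to other kinds of arcs. There are boundedly many heights at which some spiral begins or ends, or at which a crossing point lies outside the peripheral spirals. Any interval that stays far enough from these heights is a window as in (ii). The numbers $o$ add up to zero by \eqref{eq:area}.
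\end{proof}

\subsection{Removing layers}
We fix constants in the following order.

A state without robust interior sides is $J_1$-regular for a fixed $J_1$, by Lemma~\ref{lem:spirals}. Let $\tau_1$ be at least $C(J_1)$. Also let it exceed by $10$ the number of dividing points that a face can have outside $A_1,\dots,A_k$.

An attaching arc in a face is \emph{far} from a stack if it meets none of the stack's corner arcs. A triple on a side is far from the stack if none of those arcs ends within height $3$ of it on the same annulus. Two stacks are far from each other if they share no corner arc.

\begin{lemma}\label{lem:blocked}
For each $\tau$ there is a $J(\tau)$, independent of $t$, with the following property. Suppose a state has a stack of tilt at most $\tau$ and thickness $t\geq 10\kappa\tau$, and no active triple on an interior side is far from it. Then the state is $J(\tau)$-regular.
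\end{lemma}
\begin{proof}
After removing margins of height bounded in terms of $\tau$, each interior side splits into five runs. Two of them lie in the peripheral spirals of the stack. Apply Lemma~\ref{lem:spirals}. The spirals of the stack separate the other three runs of a side from each other. So all resulting spirals are normal.
\end{proof}

Put $\tau_2=\max\{\tau_1,C(J(\tau_1))\}$. Let $p\geq1$ and $t\geq10(p+\kappa\tau_2)$ be integer parameters. Put $d_0=k\tau_2(40t+3)$ and $d=d_0+40kt$.

\begin{definition}
A stack is \emph{admissible} if it has thickness $t$ and either tilt at most $\tau_1$, or tilt at most $\tau_2$ and depth at most $d$. It is \emph{long} if it has thickness $20t$ and either tilt at most $\tau_1$, or tilt at most $\tau_2$ and depth at most $d_0$.
\end{definition}

Given an admissible stack in a state $x$, delete $2p$ consecutive arcs from its middle at every corner, and call the result $Lx$. This shortens one spiral around each cusp polygon by $p$ turns. So $Lx$ is a state, with smaller $|m|$, and all remaining points keep their cyclic order on $\gamma_B$.

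By Lemmas~\ref{lem:ball} and~\ref{lem:visible}, we obtain the following rules.
\begin{enumerate}[(L1)]
\item An attaching arc far from the stack is active in $x$ if and only if it is active in $Lx$. Digging or moving along it keeps the stack admissible and commutes with $L$. The result for $x$ is a state if and only if the result for $Lx$ is.
\item Removing layers from two admissible stacks that are far from each other can be done in either order, with the same result.
\item All substacks of thickness $t$ of a long stack are admissible and give the same state $Lx$. Given an attaching arc or an admissible stack, one of these substacks is far from it.
\end{enumerate}

\begin{proposition}\label{prop:Nprime}
There is an $N'$ such that the following holds for every state with $m_0\leq N+1$ and $|m|>N'$ that has no long stack.
\begin{enumerate}[(i)]
\item The state has a robust interior side.
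\item Every admissible stack is far from some active triple on an interior side.
\end{enumerate}
\end{proposition}
\begin{proof}
If (i) fails, the state is $J_1$-regular. For large $|m|$, Lemma~\ref{lem:stacks} gives a long stack of tilt at most $\tau_1$.

Suppose (ii) fails for a stack $W$. If $W$ has tilt at most $\tau_1$, the state is $J(\tau_1)$-regular. Apply Lemma~\ref{lem:stacks}(ii) to an interval ending at $u$. This gives a stack of thickness $20t$, tilt at most $\tau_2$ and depth at most $d_0$. That stack is long.

Otherwise $W$ has tilt at most $\tau_2$ and depth at most $d$, and the state is $J(\tau_2)$-regular. By Lemma~\ref{lem:stacks}(i), the windows of $W$ lie within a bounded distance of $u$. Apply Lemma~\ref{lem:stacks}(ii) to an interval starting at $0$. For large $|m|$, this gives a stack $W'$ of thickness $20t$ well below $W$, with all windows at the same height.

We claim that $W'$ has tilt at most $\tau_1$. Consider the part of a face cut off by a corner arc of $W'$. Suppose a dividing arc there had both ends on the same interior edge. An innermost such arc would give an active triple far from $W$, unless it sits at the very end of the edge. Apart from this exception, the arcs there that meet an interior edge are corner arcs or end outside $A_1,\dots,A_k$. The claim follows from the choice of $\tau_1$. So $W'$ is long.
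\end{proof}

The operation $L$ may change the contact manifold, but for suitable parameters it does not affect tightness.

\begin{lemma}\label{lem:periodic}
There are $p$ and $t\geq 10(p+\kappa\tau_2)$ such that, for every admissible stack in every state $x$, the manifold $M(x)$ is tight if and only if $M(Lx)$ is.
\end{lemma}
\begin{proof}
There are finitely many patterns of numbers $o$ with tilt at most $\tau_2$. Fix one, and extend it periodically to $\partial X\times\R$. The prism over each cusp polygon has its boundary divided by two helices, as in the model \eqref{eq:model}. Apply flexibility in the quotient by one period. This shows that the prisms can be filled with periodic tight structures that fit together with the walls and with standard neighborhoods of the vertical edges. Choose a convex torus $F$ close to a horizontal one, and let $Q$ be the region between $F$ and its next translate.

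Suppose $x$ has an admissible stack with this pattern. In each block, the spirals of the stack can be cut off by disks with a single dividing arc. Gluing tight balls along such disks gives a tight ball. So by (F1) we may assume that the structure between these disks is the periodic one. Hence $M(x)$ contains at least $t/4$ consecutive copies of $Q$, and $M(Lx)$ is obtained by deleting $p$ of them.

The first copy of $F$ bounds a solid torus containing the core. Consider the set of tight structures on this solid torus, with one extra element that stands for all overtwisted ones. This set is finite by (F3). Adding a copy of $Q$ defines a self-map $f$ of it, so $f^{r+p}=f^r$ for some $p$ and all large $r$. Choose $p$ to work for all patterns, and then choose $t$ large. The solid tori that end after the last copy of $Q$ in $M(x)$ and in $M(Lx)$ are then either both overtwisted or isotopic. Their complements agree.
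\end{proof}

\section{Certificates of tightness}\label{sec:certificates}

\begin{definition}
A \emph{certificate} consists of a generic filling datum, a state $x_0$, and parameters $p,t$ as above. Compute $N$ and $N'$, enlarged so that $x_0$ has $m_0\leq N$ and $|m|\leq N'$. Form the finite undirected graph whose vertices are the states with
\begin{equation}\label{eq:box}
m_0\leq N+1,\qquad |m|\leq N',
\end{equation}
and whose edges are the legal moves, the operations $S_i^\pm$, and the operations $L$. The certificate is \emph{valid} if no state in the component of $x_0$ has a fatal move.
\end{definition}

\begin{theorem}\label{thm:certificate}
If a certificate is valid, then $M(x_0)$ is tight. Conversely, if $M(x_0)$ is tight, then the certificate is valid for some $p$ and $t$.
\end{theorem}

For the converse, choose $p$ and $t$ as in Lemma~\ref{lem:periodic}. Then all states in the component of $x_0$ describe tight closed manifolds, so none has a fatal move.

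For the first claim, fix a valid certificate. We remove the two restrictions in \eqref{eq:box} one at a time.

\subsection{Stabilizing the edges}
Call a class $y'$ a \emph{lower neighbor} of $y$, and $y$ an \emph{upper neighbor} of $y'$, if $y=S_i^\pm y'$ or if $y'$ is the class of $Lx$ for some state $x$ of $y$. By Proposition~\ref{prop:traversal}, the classes in the component of $x_0$ are tight. They form a set that is closed under passing to neighbors within \eqref{eq:box}. Let $\K$ be the smallest set containing them that is closed under passing to upper neighbors with $m_0\leq N+1$.

\begin{proposition}\label{prop:edges}
Every $y\in\K$ is tight, and all its lower neighbors lie in $\K$.
\end{proposition}
\begin{proof}
We use induction on $m_0+|m|$. Passing to an upper neighbor never decreases any $m_i$. So if $y$ satisfies \eqref{eq:box}, it belongs to the component of $x_0$, and we are done. Assume $|m|>N'$.

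A \emph{reduction} of $y$ is an edge bypass, a core bypass, or an admissible stack in a state of $y$. A stack is visible in the state that contains it. Call a reduction \emph{known} if the resulting lower neighbor lies in $\K$. That neighbor is then tight by induction. By definition of $\K$ and Lemma~\ref{lem:visible}, some state of $y$ has a known visible reduction.

Consider two reductions of one of the following kinds:
\begin{itemize}
\item disjoint bypasses, one of them along a robust interior side;
\item a stack and a far bypass, or two far stacks, visible in the same state.
\end{itemize}
If one of them is known, so is the other. Indeed, by Lemma~\ref{lem:annulus}, (L1) and (L2), their results either coincide or have a common lower neighbor. (If both bypasses lie on $A_i$, robustness ensures $m_i\geq3$.) The common neighbor lies in $\K$ by induction, and $\K$ is closed under passing to upper neighbors. In particular, (K1) and (K2) hold.

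Now let $x$ be a state of $y$ with a known visible reduction. We claim that all its visible reductions are known, that it has no fatal move, and that every legal move leads to a state with a known visible reduction.

Suppose first that $x$ has a long stack. By (L3), every visible reduction is far from one of its substacks, and all substacks give the same result. So all visible reductions are known. Any move is also far from some substack. If the move were fatal, then by (L1) it would be fatal for $Lx$, whose class is tight. If it is legal, the substack persists and gives the same lower neighbor.

Suppose now that $x$ has no long stack. By Proposition~\ref{prop:Nprime}, $x$ has a robust interior side, and every admissible stack is far from a visible bypass. Hence some visible bypass is known. By Lemma~\ref{lem:robust}, all visible bypasses are known, and therefore so are all admissible stacks. The same lemma gives the statements about moves. This proves the claim.

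By Proposition~\ref{prop:traversal}, $y$ is tight, and the claim applies to all states of $y$. Every reduction is visible in some state, so every reduction is known.
\end{proof}

\subsection{Stabilizing the core}
For $n\leq N$, let $\K_n\subset\X_n$ consist of the structures $X(y)$ with $y\in\K$ and $m_0=n$. For $n>N$, let $\K_n$ consist of the stabilizations of elements of $\K_{n-1}$.

\begin{proposition}\label{prop:core}
Every element of $\K_n$ is tight. If it is a stabilization of $\xi'\in\X_{n-1}$, then $\xi'\in\K_{n-1}$.
\end{proposition}
\begin{proof}
Let $n\leq N$ and $y\in\K$. All edge stabilizations of $y$ lie in $\K$, so $X(y)$ is tight by Proposition~\ref{prop:edges} and Lemma~\ref{lem:FT}(i). Suppose $X(y)=X(S_0^\pm y')$. By Lemma~\ref{lem:FT}(ii), the classes $S_0^+y$ and $S_0^+S_0^\pm y'$ have a common iterated edge stabilization. It has $m_0\leq N+1$, so it lies in $\K$. By Proposition~\ref{prop:edges}, $y'\in\K$.

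Now let $n>N$, and assume the proposition for all smaller values. Consider classes $y$ with $m_0=n$. Call a cusp bypass $\Delta$ of $y$ \emph{known} if $X(y)\setminus\Delta\in\K_{n-1}$. Let $\mathcal A$ be the set of classes that have a known cusp bypass. It is closed under edge stabilization. Call an edge bypass \emph{known} if $y\setminus\Delta\in\mathcal A$.

We show by induction on $|m|$ that every $y\in\mathcal A$ is tight and that all its edge and cusp bypasses are known. Condition (K1) holds by the two induction hypotheses. To check (K2), let $\Delta,\Delta'$ be disjoint, with $\Delta$ known. There are four cases.
\begin{itemize}
\item \emph{Both are cusp bypasses.} Their attaching arcs lie in a common annulus of fibers, since $n>5$. By Lemma~\ref{lem:annulus}, $X(y)\setminus\Delta$ and $X(y)\setminus\Delta'$ are equal or are stabilizations of the same element of $\X_{n-2}$. That element lies in $\K_{n-2}$ by induction on $n$. So $\Delta'$ is known.
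\item \emph{Both are edge bypasses.} The same argument applies to $y\setminus\Delta$ and $y\setminus\Delta'$, by induction on $|m|$.
\item \emph{$\Delta$ is a cusp bypass and $\Delta'$ is an edge bypass.} Then $\Delta$ is a known cusp bypass of $y\setminus\Delta'$, so $y\setminus\Delta'\in\mathcal A$.
\item \emph{$\Delta$ is an edge bypass and $\Delta'$ is a cusp bypass.} Then $\Delta'$ is a cusp bypass of $y\setminus\Delta\in\mathcal A$. It is known by induction on $|m|$, and $X(y\setminus\Delta)=X(y)$.
\end{itemize}
By Lemma~\ref{lem:visible}, a known bypass is visible in some state of $y$. By Proposition~\ref{prop:N}, every state of $y$ has a robust side. So Lemma~\ref{lem:robust} and Proposition~\ref{prop:traversal} show that $y$ is tight and that all its bypasses are known. This completes the induction on $|m|$.

Finally, let $\xi\in\K_n$. Write $\xi=X(z)$ with $z=S_0^\pm y$ and $X(y)\in\K_{n-1}$. Then $z$ and all its iterated edge stabilizations lie in $\mathcal A$. So $\xi$ is tight by Lemma~\ref{lem:FT}(i). Suppose also that $\xi=X(S_0^\pm y')$. By Lemma~\ref{lem:FT}(ii), some iterated edge stabilization of $S_0^\pm y'$ lies in $\mathcal A$. It has a core bypass that leads to $X(y')$, and this bypass is known. Hence $X(y')\in\K_{n-1}$.
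\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:certificate}]
Only the first claim remains. Every iterated stabilization of $X(x_0)$ lies in some $\K_n$, and so is tight by Proposition~\ref{prop:core}. By Lemma~\ref{lem:FT}(i), $M(x_0)$ is tight.
\end{proof}

\section{Tightness is decidable}\label{sec:algorithm}

We use the Giroux correspondence: two open books support contactomorphic manifolds if and only if they are related by conjugation and by positive stabilizations and destabilizations \cite{Giroux02,BHH,LV}.

\begin{theorem}\label{thm:main}
There is an algorithm that takes an open book and decides whether the contact structure it supports is tight.
\end{theorem}
\begin{proof}
We describe two searches, to be run in parallel. Exactly one of them terminates.

The first search enumerates all open books related to the input by the operations of the Giroux correspondence, together with all arcs on their pages. It stops when it finds an arc that veers strictly to the left. By \cite{HKM}, or \cite[Corollary~5.5]{FLOR}, this happens if and only if the input is overtwisted.

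The second search enumerates all valid certificates and converts each state $x_0$ into an open book for $M(x_0)$. To do so, subdivide each face by Legendrian arcs into disks that contain one dividing arc each. Together with the core, the edges and the tight blocks, these disks form a contact cell decomposition. The ribbon of its $1$-skeleton is a page, and the disks determine the monodromy \cite{Giroux02}. All of this is read off from the finite data of $x_0$.

Starting from these open books, the search generates all open books that can be reached by:
\begin{itemize}
\item the operations of the Giroux correspondence;
\item composing the monodromy with a positive Dehn twist along a non-separating curve;
\item passing from a boundary connected sum of open books to one summand.
\end{itemize}
It stops when the input appears.

Every open book generated is tight, by Theorem~\ref{thm:certificate} and \cite{Wand}. Conversely, suppose the input is tight. By Proposition~\ref{prop:reduction}, its contact manifold is a summand of a Legendrian surgery on a tight generic filling. That filling has a valid certificate by Theorem~\ref{thm:certificate}. Every Legendrian knot lies as a non-separating curve on a page of some supporting open book, where Legendrian surgery amounts to a positive Dehn twist. Connected sums are supported by boundary connected sums. So the input eventually appears.
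\end{proof}

In particular, the criterion of Honda, Kazez and Mati\'c can be made finite.

\begin{corollary}
There is a computable function $f$ with the following property. Suppose an open book has a description of length at most $n$ and supports an overtwisted contact structure. Then at most $f(n)$ positive stabilizations and destabilizations turn it into an open book that is not right-veering.
\end{corollary}
\begin{proof}
There are finitely many such descriptions. Select the overtwisted ones by Theorem~\ref{thm:main}, run the first search on each of them, and take the largest number of steps used.
\end{proof}

\end{document}
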